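\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dec}{Dec}

\begin{document}

\title{Random quantum circuits decouple in optimal depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study circuits of independent random two-qubit gates on $n$ qubits. Brown and Fawzi proved that all-to-all circuits of depth $O(\log^3 n)$ satisfy the one-shot decoupling inequality up to a small linear loss in entropy. They left open the optimal depth and the case of lattices. We prove the inequality for every state and every channel, with no loss in entropy, after $O(\sum_k 1/\phi(k))$ rounds of gates, where $\phi$ is an isoperimetric profile of the architecture. This gives depth $O(n^{1/D})$ for brickwork circuits in $D$ dimensions, depth $O(\log n)$ on expanders, and $O(n\log n)$ gates in the all-to-all model. Each of these orders is optimal. Random Clifford circuits of the same sizes encode stabilizer codes that meet the quantum Gilbert--Varshamov bound.
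\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a system of $n\ge2$ qubits labelled by $[n]=\{1,\dots,n\}$. A \emph{round} is a finite ordered list of two-element subsets of $[n]$. An \emph{architecture} is a sequence of independent random rounds. The rounds may be deterministic and need not have the same law. The \emph{random circuit} $U_t$ first applies a random one-qubit gate to every qubit. It then applies a random two-qubit gate to each pair listed in rounds $1,\dots,t$, in order. The gates are independent, and are either all Haar distributed or all uniform Clifford gates. The initial layer has no effect on the law of the circuit once every qubit has met a two-qubit gate.

Let $\rho$ be a state on $AE$ and let $\cT$ be a quantum channel from $A$ to $B$, where $E$ and $B$ are finite-dimensional. Let $\omega=(\mathrm{id}\otimes\cT)(\Phi)$ be the Choi state of $\cT$ on $AB$, with $\Phi$ the maximally entangled state of two copies of $A$. The \emph{decoupling error} of a unitary $U$ on $A$ is
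\begin{equation}
\Dec(U):=\big\|(\cT\otimes\mathrm{id}_E)(U\rho\,U^*)-\omega_B\otimes\rho_E\big\|_1 .
\end{equation}
The one-shot decoupling theorem of Dupuis, Berta, Wullschleger and Renner \cite{DBWR} states that a Haar distributed $U\in \mathrm U(2^n)$ satisfies
\begin{equation}\label{eq:haar}
\E\Dec(U)\le\Gamma(\rho,\cT):=2^{-\frac12H_2(A|E)_\rho-\frac12H_2(A|B)_\omega}.
\end{equation}
Here $H_2(A|E)_\rho=-\log_2\inf_\zeta\tr[(\zeta^{-1/4}\rho\,\zeta^{-1/4})^2]$, with the infimum over invertible states $\zeta$ on $E$. Many coding theorems of quantum information theory follow from \eqref{eq:haar}. We ask how many rounds are needed before $U_t$ satisfies the same bound. Section \ref{sec:res} states our answer, and Section \ref{sec:back} compares it with earlier work.

\section{Results}\label{sec:res}

\subsection*{The isoperimetric time of an architecture}
For $S\subseteq[n]$, say that a pair \emph{crosses} $S$ if exactly one of its elements lies in $S$. Given a round, let $M(S)$ be the largest number of disjoint pairs in it that cross $S$. A \emph{profile} of an architecture is a non-decreasing function $\phi\colon\{1,\dots,\lfloor n/2\rfloor\}\to(0,\infty)$ such that every round satisfies
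\begin{equation}\label{eq:profile}
\E\,2^{-M(S)}\le 2^{-\phi(|S|)}\qquad\text{for all $S$ with }1\le|S|\le n/2 .
\end{equation}
For deterministic rounds this says that $M(S)\ge\phi(|S|)$. Put
\begin{equation}\label{eq:tau}
\tau:=\sum_{k=1}^{\lfloor n/2\rfloor}\frac1{\phi(k)},
\qquad
\eps_t:=C_*\big(e^{-c_*\phi(1)t}+e^{-c_*n}\big).
\end{equation}
There are absolute constants $c_*,C_*>0$ for which the next three theorems hold, for every $n$ and every architecture with profile $\phi$.

\begin{thm}[Decoupling]\label{thm:dec}
If $t\ge C_*\tau$, then for every state $\rho$ and every channel $\cT$,
\[
\E\Dec(U_t)\le\Gamma(\rho,\cT)+\eps_t .
\]
\end{thm}

\begin{thm}[Code distance]\label{thm:code}
Let the gates be Clifford gates and let $t\ge C_*\tau$. Fix any $k\ge1$ input qubits as logical qubits and set the others to $|0\rangle$. The $[[n,k]]$ stabilizer code encoded by $U_t$ satisfies, for every $1\le d\le n$,
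\[
\pr(\mathrm{distance}\le d)\le 2^{k-n}\sum_{j=1}^d\binom nj3^j+\eps_t .
\]
\end{thm}

The first term on the right is the one that defines the quantum Gilbert--Varshamov bound. Both theorems follow from one estimate on Pauli strings. For $\mu\in\Omega:=\{0,1,2,3\}^n$, let $\sigma_\mu$ be the corresponding tensor product of the matrices $I,X,Y,Z$, and put
\[
u_{\mu\nu}:=2^{-n}\tr[\sigma_\nu U_t\sigma_\mu U_t^*],\qquad Q_t(\mu,\nu):=\E\,u_{\mu\nu}^2 .
\]
For a Haar unitary this expectation equals $1/(4^n-1)$ whenever $\mu,\nu\ne0$.

\begin{thm}[Total excess over the uniform kernel]\label{thm:pauli}
If $t\ge C_*\tau$, then
\[
\sum_{\mu\ne0}\ \sum_{\nu\ne0}\big(Q_t(\mu,\nu)-(1+\eps_t)4^{-n}\big)_+\le\eps_t .
\]
\end{thm}

We now specialize to the standard architectures. In the \emph{brickwork circuit} on the box $[L]^D$, where $n=L^D$, a round consists of $2D$ layers: the odd and the even edges in each coordinate direction. The \emph{edge expansion} of a connected graph on $[n]$ is $h=\min_{1\le|S|\le n/2}|\partial S|/|S|$, where $\partial S$ is the set of edges crossing $S$.

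\begin{cor}[Standard architectures]\label{cor:ex}
Fix $\beta>0$. For large $n$, the conclusions of Theorems \ref{thm:dec}--\ref{thm:pauli} hold with error $\eps_t\le n^{-\beta}$ in each of the following cases.
\begin{enumerate}[\upshape(a)]
\item The brickwork circuit in any fixed dimension $D$, at depth $O(n^{1/D})$.
\item Rounds that list every edge of a graph of maximum degree $\Delta$ and edge expansion $h$ once, after $O(\Delta h^{-1}\log n)$ rounds. On a bounded-degree expander whose edges are grouped into $\Delta+1$ matchings, this is depth $O(\log n)$.
\item Layers given by independent uniform perfect matchings ($n$ even), at depth $O(\log n)$.
\item Gates on independent uniform pairs, after $O(n\log n)$ gates. This circuit has depth $O(\log n)$ with high probability.
\end{enumerate}
\end{cor}

\noindent{\bf Remark.} Parts (a), (c) and (d) settle the questions on lattices and on logarithmic depth left open in \cite{BFdec}. Section \ref{sec:ex} gives the lower bounds. Decoupling requires depth $\Omega(n^{1/D})$ in (a), depth $\Omega(\log n)$ and at least $1/(2h)$ rounds in (b), and $\Omega(n\log n)$ gates in (d). Linear code distance requires depth $\Omega(n^{1/D})$ in (a) and depth $\Omega(\log n)$ in every architecture.

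\subsection{Basic notation}
The letters $c,C$ denote positive absolute constants that may change from line to line. We do not optimize them. For $\mu\in\Omega$ we write $\supp\mu=\{x\colon\mu_x\ne0\}$, and call $|\mu|=|\supp\mu|$ the \emph{weight} of $\mu$. The restriction of $\mu$ to $R\subseteq[n]$ is $\mu|_R$. Real functions on $\Omega$ are column vectors. The inner product $\langle\cdot,\cdot\rangle$, the norm $\|\cdot\|_2$ and the operator norm $\|\cdot\|$ refer to counting measure. We write $\one$ for the constant function and $\one_\mu,\one_{\cA}$ for indicators. For a matrix $W$ we put $W(\mu,\cA)=\sum_{\nu\in\cA}W(\mu,\nu)$.

\section{Background and related results}\label{sec:back}

\subsection{Decoupling by random circuits}
The speed at which local dynamics decouples is central to the black hole model of Hayden and Preskill \cite{HP}, in which the qubits lie on a two-dimensional surface. The closest result to Theorem \ref{thm:dec} is due to Brown and Fawzi \cite{BFdec}. For model (d) and each fixed $\delta>0$ they proved
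\[
\E\Dec\le\big(4^{\delta n}\,\Gamma^2+1/\mathrm{poly}(n)\big)^{1/2}
\]
after $O_\delta(n\log^2n)$ gates, or depth $O_\delta(\log^3n)$, with the entropies evaluated at $\zeta=\rho_E$ and $\zeta=\omega_B$. Corollary \ref{cor:ex}(d) removes the extra logarithms and the factor $4^{\delta n}$. Their proof uses the fact that, on the complete graph, the weight of a Pauli string is a birth-and-death chain. This fails on a lattice.

On lattices, weaker forms of decoupling are known for partial traces and particular input states. These were obtained in \cite{BFscr} at depth $n^{1/D}$ times a logarithmic factor. Harrow and Mehraban \cite{HM} obtained them at depth $O(n^{1/D})$, for an architecture made of long one-dimensional circuits run along each coordinate direction in turn. For $D=1$, Corollary \ref{cor:ex}(a) already follows from the spectral gap bound of \cite{BHH}. As far as we know, it is new for every $D\ge2$.

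\subsection{Codes from random Clifford circuits}
Brown and Fawzi \cite{BFcode} showed that model (d) comes within any fixed gap in rate of the Gilbert--Varshamov bound at depth $O(\log^3n)$. Anand, Gorokhovsky, Hritz and Sun \cite{AGHS} recently achieved this at depth $O(\log n)$ in model (c), for a wider class of gate distributions than ours. In that model, what Theorem \ref{thm:code} adds is the removal of the gap in rate. Kroll and Helsen \cite{KH} proved that one-dimensional brickwork circuits reach distance $d$ at depth $O(d)$, for $d=\Omega(\log n)$ and $d=o(n)$. Theorem \ref{thm:code} gives linear distance at optimal depth in all dimensions and on all bounded-degree expanders.

Protection against independent noise below capacity is a weaker requirement, for which much smaller depths can suffice \cite{Gul,KH}. There are also specially designed shallow circuits with all-to-all connectivity, such as the exact $2$-designs with ancillas of \cite{CLLW} and the encoders of \cite{Zha}.

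\subsection{Unitary designs}
Approximate $2$-designs decouple when their error is exponentially small in $n$ \cite{SDTR}. A polynomially small error is not enough, even if it is a relative error. Indeed, such designs exist on a line at depth $O(\log n)$ \cite{SHH}, and brickwork circuits are now known to be examples \cite{Brick,Unstr}, whereas decoupling on a line requires linear depth. Strong designs of optimal depth were constructed in \cite{FGHD,PBOM}. The Pauli mixing property used in \cite{FGHD} controls one row of $Q_t$ at a time. Theorem \ref{thm:pauli} controls the excess summed over all $4^n-1$ rows, which is what our applications need.

\subsection{Sources of the techniques}
The Markov chain on Pauli strings comes from \cite{ODP,HL}. The reductions of decoupling and of code distance to this chain follow \cite{BFdec,BFcode}. The dual process of Section \ref{sec:chain} is a biased voter model. It is the identity--swap expansion of second moments \cite{NVH}, in the biased random walk form used by Dalzell, Hunter-Jones and Brand\~ao \cite{DHB}. The Fourier symmetry that we use underlies the quantum MacWilliams identities \cite{SL}. Hitting times of high weight are combined with reversibility in \cite{AGHS}. Bounding a convergence time by a sum over an isoperimetric profile is familiar from \cite{LK}.

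\section{Proofs}

Most of this section proves Theorem \ref{thm:pauli}. By increasing $C_*$ we may assume throughout that $n$ exceeds any given absolute constant.

\subsection{Proof idea}
The matrix $Q_t$ is the transition matrix of a Markov chain on $\Omega$. Its entries are not all close to $4^{-n}$, because a string of small weight may be slow to grow. Call a string \emph{heavy} if its weight exceeds $2n/3$. We prove two statements.
\begin{enumerate}[(a)]
\item The probability of avoiding heavy strings for $C\tau$ rounds is small even after summing over all non-zero starting strings.
\item Between two heavy strings, the transition probability over $C\tau$ rounds is at most $(1+\eps)4^{-n}$, with $\eps$ small.
\end{enumerate}
The theorem follows by applying (a) at both ends of a trajectory and (b) in the middle.

The architecture enters through a dual process of subsets of $[n]$. The size of this subset is a time change of the same biased random walk for every architecture, and the profile bounds the time change. The resulting tail bound is enough for (a). Statement (b) needs cancellation. We show that $C\tau$ rounds shrink the $\ell^2$ norm by a factor $e^{-cn}$, apart from the components of small weight and of small Fourier weight. Those two components are again controlled by the dual process.

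\medskip
\noindent{\bf Organization of the proof.}
Section \ref{sec:chain} introduces the chain and its dual. Section \ref{sec:exit} proves the tail bound, and Section \ref{sec:weight} deduces (a). Section \ref{sec:contr} proves the $\ell^2$ estimate, and Section \ref{sec:heavy} deduces (b). The theorems are proved in Sections \ref{sec:glue} and \ref{sec:appl}. Section \ref{sec:ex} treats the examples and the lower bounds.

\subsection{The Pauli chain and its dual}\label{sec:chain}
For a set $e$ of one or two qubits, let $\Pi_e$ be the following transition matrix on $\Omega$. If $\mu|_e=0$, do nothing. Otherwise, replace $\mu|_e$ by a uniform non-zero string on $e$. On the coordinates in $e$, this is the orthogonal projection onto the span of $\one_0$ and $\one$. The matrix $\Pi:=\prod_x\Pi_{\{x\}}$ is the orthogonal projection onto the space $\cV$ of functions of $\supp\mu$, and it commutes with every $\Pi_e$.

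We use the standard second moment formula \cite{HL,BFdec}. If $G$ is a Haar or uniform Clifford gate on $e$, and $\mu,\mu'$ are strings on $e$, then
\[
\E\big[G\sigma_\mu G^*\otimes G\sigma_{\mu'}G^*\big]=\one\{\mu=\mu'\}\sum_\nu\Pi_e(\mu,\nu)\,\sigma_\nu\otimes\sigma_\nu .
\]
Define the \emph{matrix of a random round} $(e_1,\dots,e_r)$ to be $\Pi\,\E[\Pi_{e_1}\cdots\Pi_{e_r}]$. Applying the formula gate by gate shows that $Q_t$ is the product of the matrices of rounds $1,\dots,t$, and that
\begin{equation}\label{eq:second}
\E[u_{\mu\nu}u_{\mu'\nu'}]=\one\{\mu=\mu',\,\nu=\nu'\}\,Q_t(\mu,\nu).
\end{equation}
A round matrix is \emph{admissible} if the round satisfies \eqref{eq:profile}. Reversing a round does not change $M(S)$, so the transpose of an admissible matrix is admissible. Every product $W$ of admissible matrices is doubly stochastic, has $W(0,0)=1$, and satisfies $W=\Pi W=W\Pi$.

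\medskip
\noindent{\bf The dual process.}
For $S\subseteq[n]$, let $I_S(\mu)=\one\{\supp\mu\subseteq S\}$. Then $\Pi I_S=I_S$, and $\Pi_eI_S=I_S$ if the pair $e$ does not cross $S$. Three of the fifteen non-zero strings on a pair vanish at a given site. Hence
\begin{equation}\label{eq:onegate}
\Pi_eI_S=\tfrac15I_{S\cup e}+\tfrac45I_{S\setminus e}\qquad\text{if $e$ crosses $S$}.
\end{equation}
Let $W$ be a product of $t$ admissible matrices. Sample the corresponding rounds independently, and read the whole list of pairs from last to first. Start from $S_0=S$. Whenever the current pair crosses the current set, add the pair to the set with probability $1/5$ and remove it otherwise. We call this a \emph{step}. A step changes the membership of exactly one site. Let $S_s$ be the set after $s$ rounds and let $Y_s=|S_s|$. By \eqref{eq:onegate},
\begin{equation}\label{eq:dual}
WI_S=\E_S[I_{S_t}].
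\end{equation}
The sets $\varnothing$ and $[n]$ are absorbing, and $4^{Y_s}$ is a martingale. We drive the steps by a random walk $(Z_i)_{i\ge0}$ on $\mathbb Z$, independent of the rounds. It starts at $|S|$ and has increments $+1$ and $-1$ with probabilities $1/5$ and $4/5$. The size of the set after its $i$th step, if that step occurs, is $Z_i$.

\medskip
\noindent{\bf The Fourier transform.}
Let $\chi_\mu(\nu)$ be $1$ if $\sigma_\mu$ and $\sigma_\nu$ commute and $-1$ otherwise. The matrix $F(\mu,\nu)=2^{-n}\chi_\mu(\nu)$ is symmetric and orthogonal, and is a tensor product over the sites. At one site it exchanges $\one_0$ and $\frac12\one$. Therefore $F$ commutes with every $\Pi_e$, and
\begin{equation}\label{eq:v}
Fv_S=v_{S^c},\qquad\text{where }v_S:=2^{-|S|}I_S .
\end{equation}

\subsection{Exit times for the dual process}\label{sec:exit}
Since $M(S)\le|S|$ and $\phi$ is non-decreasing, we have
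\begin{equation}\label{eq:phitau}
\tau\ge1\qquad\text{and}\qquad\phi(j)\ge j/\tau .
\end{equation}

\begin{lem}[Leaving an interval]\label{lem:exit}
There are absolute constants $c_1,C_1>0$ such that, for every starting set, every integer $1\le j\le n/2$ and every $t\ge C_1\tau$,
\[
\pr\big(j\le Y_s\le n-j\text{ for all }0\le s<t\big)\le e^{-c_1\phi(j)t}.
\]
\end{lem}

\begin{proof}
Call the event $\cA$. Put $\lambda=\phi(j)$, $m(y)=\min(y,n-y)$ and $m_s=m(Y_{s-1})$. Let $M_s\le m_s$ be the value of $M(S_{s-1})$ for the $s$th round. When $m_s\ge j$, put $w_s=\lambda/\phi(m_s)\le1$. Since $M(S)=M(S^c)$, Jensen's inequality and \eqref{eq:profile} show that $2^{-w_sM_s}$ then has conditional expectation at most $2^{-\lambda}$, given the first $s-1$ rounds of the process. Successive conditioning gives $\E[\one_\cA2^{-\sum_{s\le t}w_sM_s}]\le2^{-\lambda t}$. Hence
\begin{equation}\label{eq:few}
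\pr\Big(\cA,\ \sum_{s\le t}w_sM_s\le\lambda t/2\Big)\le2^{-\lambda t/2}.
\end{equation}

Round $s$ contains at least $M_s$ steps. To see this, fix $M_s$ disjoint pairs of the round that cross $S_{s-1}$. If neither site of such a pair has changed membership before its turn, then one of them changes at its turn. So at least $M_s$ distinct sites change membership during the round.

Define
\[
g(y)=\min\Big(1,\frac{\lambda}{\phi(\lceil m(y)/2\rceil)}\Big)\quad\text{for }1\le y\le n-1,
\]
and $g(y)=0$ for all other integers. Then $\sum_yg(y)\le4\lambda\tau$. On $\cA$, each of the first $M_s$ steps of round $s$ starts from a size $y$ with $|y-Y_{s-1}|<m_s$. Such a size has $1\le m(y)<2m_s$, so $g(y)\ge w_s$. Thus, on $\cA$,
\begin{equation}\label{eq:G}
\sum_{s\le t}w_sM_s\le G:=\sum_{i\ge0}g(Z_i).
\end{equation}

It remains to bound $G$. Let $Z'$ be the walk started at $0$, and let $T$ be the time at which it first hits $-1$. Then $\pr(T>i)\le\E\,2^{Z'_i}=(4/5)^i$, so $\E[Te^{T/5}]<\infty$. Cut the path of $Z$ at its first visits to $Z_0-1,Z_0-2,\dots$. This writes $G$ as a sum of independent terms indexed by $y\le Z_0$, where the term with index $y$ is distributed as $G_y:=\sum_{i<T}g(y+Z'_i)$. Since $G_y\le T$, we have $e^{G_y/5}\le1+G_ye^{T/5}$. Also $\sum_{y\in\mathbb Z}G_y=T\sum_yg(y)$. Therefore
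\[
\E\,e^{G/5}\le\exp\Big(\sum_{y\in\mathbb Z}\E[G_ye^{T/5}]\Big)\le e^{C\lambda\tau}.
\]
Together with \eqref{eq:few} and \eqref{eq:G}, this gives $\pr(\cA)\le2^{-\lambda t/2}+e^{C\lambda\tau-\lambda t/10}$. As $\lambda\tau\ge1$, the lemma follows.
\end{proof}

\begin{lem}[Tail of the size]\label{lem:tail}
There is an absolute constant $C_0\ge\max(1,C_1)$ such that, for $t\ge C_0\tau$, $S\subseteq[n]$ and $0\le k\le n$,
\[
\pr_S(Y_t\ge k)\le3\cdot0.27^{\,\min(k,\,n-|S|)}.
\]
\end{lem}

\begin{proof}
Let $r=\min(k,n-|S|)$, which we may take to be positive, and let $j=\lceil r/20\rceil$. If $Y_t\ge k$, then one of three events occurs.

The first is that $Y$ stays in $[j,n-j]$ before time $t$. By Lemma \ref{lem:exit} and \eqref{eq:phitau}, this has probability at most $e^{-c_1C_0r/20}$, which is at most $4^{-r}$ for large $C_0$. The second is that $Y$ takes a value of at least $n-j+1$. Since $4^{Y_s}$ is a martingale, this has probability at most $4^{|S|-n+j-1}$. The third is that $Y$ takes a value of at most $j-1$ and later a value of at least $k$. For the same reason, this has probability at most $4^{j-1-k}$. Each of the three bounds is at most $4^{-0.95r}\le0.27^r$.
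\end{proof}

Fix an integer $\ell\ge C_0\tau$ until the end of Section \ref{sec:heavy}. A \emph{block} is a product of at least $\ell$ admissible matrices. Products and transposes of blocks are blocks. A quantity is \emph{negligible} if it is at most $C(e^{-c\phi(1)\ell}+e^{-cn})$ for some absolute constants $c,C$. Products, square roots and sums of boundedly many negligible quantities are negligible.

Apply \eqref{eq:dual} with $S=R^c$, and note that $\supp\mu\subseteq S_t$ forces $Y_t\ge|\mu|$. Lemma \ref{lem:tail} then shows that every block $W$ satisfies
\begin{equation}\label{eq:hole}
W\big(\mu,\{\nu\colon\nu|_R=0\}\big)\le3\cdot0.27^{\,\min(|\mu|,|R|)}\qquad(\mu\in\Omega,\ R\subseteq[n]).
\end{equation}

\subsection{Reaching a heavy string}\label{sec:weight}
Let $\delta=10^{-4}$. Divide the non-zero strings into \emph{light}, \emph{medium} and \emph{heavy} ones:
\[
\cL=\{1\le|\mu|\le\delta n\},\qquad\cM=\{\delta n<|\mu|\le2n/3\},\qquad\cH=\{|\mu|>2n/3\}.
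\]
Since $\sum_\mu100^{-|\mu|}=1.03^n$, we have
\begin{equation}\label{eq:count}
|\cL|+1\le100^{\delta n}1.03^n\le1.04^n .
\end{equation}
Define $\psi(\mu)=0.3^{|\mu|}$ for $\mu\ne0$, and $\psi(0)=0$.

\begin{lem}[Weights after one block]\label{lem:weight}
Let $W$ be a block.
\begin{enumerate}[\upshape(a)]
\item $W(\mu,\cL)\le11\,\psi(\mu)$ for every $\mu$.
\item $W(\mu,\cH^c)\le6e^{-0.03\delta n}$ whenever $|\mu|>\delta n$.
\item $\langle\psi,W\psi\rangle$ and $\|W\psi\|_2$ are negligible.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The case $\mu=0$ is clear. Otherwise let $R$ be a uniform set of size $k=\lfloor0.99|\mu|\rfloor$. A given light string vanishes on $R$ with probability at least $(1-\delta n/(n-k))^k\ge0.99^k$. Averaging \eqref{eq:hole} over $R$ gives
\[
W(\mu,\cL)\le3\,(3/11)^k\le11\,(3/11)^{0.99|\mu|}\le11\cdot0.3^{|\mu|}.
\]

(b) Let $R$ contain each site independently with probability $\delta$. Averaging \eqref{eq:hole} gives
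\[
(1-\delta)^{2n/3}\,W(\mu,\cH^c)\le3\cdot0.27^{\delta n}+3(1-0.73\delta)^n\le6e^{-0.73\delta n}.
\]
The claim follows because $(1-\delta)^{2/3}\ge e^{-0.7\delta}$.

(c) Let $S$ contain each site independently with probability $0.3$. Then $\E I_S=\psi+\one_0$. Moreover, $\langle\psi+\one_0,I_{S'}\rangle=1.9^{|S'|}$ for every set $S'$. Let $Y$ be the final size of the dual process of $W$ started from $S$. By \eqref{eq:dual},
\[
\langle\psi,W\psi\rangle=\E\,1.9^{Y}-1\le\sum_{k=1}^n1.9^k\,\pr(Y\ge k).
\]
Put $p=e^{-c_1\phi(1)\ell}$. Lemma \ref{lem:exit} with $j=1$ gives $\pr_S(0<Y<n)\le p$, and the martingale gives $\pr_S(Y=n)\le4^{|S|-n}$. Combining these with Lemma \ref{lem:tail}, we get for $k\ge1$ that
\[
\pr_S(Y\ge k)\le\min(p,\,3\cdot0.27^k)+3\cdot0.27^{\,n-|S|}\le\sqrt{3p}\;0.52^k+3\cdot0.27^{\,n-|S|}.
\]
Now $\E\,0.27^{\,n-|S|}=0.489^n$. Since $1.9\cdot0.52<1$ and $1.9\cdot0.489<0.93$, we obtain $\langle\psi,W\psi\rangle\le C\sqrt p+C\,0.93^n$. Applying this to the block $W^\top W$ bounds $\|W\psi\|_2^2$.
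\end{proof}

Given blocks $W_1,W_2,\dots$, we write $X_0,X_1,\dots$ for the Markov chain whose $i$th transition matrix is $W_i$.

\begin{prop}[Total mass of slow trajectories]\label{prop:slow}
There is an absolute constant $N_1$ such that, for any blocks $W_1,\dots,W_{N_1}$, the sum
\[
\sum_{\mu\ne0}\pr_\mu\big(X_i\notin\cH\text{ for all }0\le i\le N_1\big)
\]
is negligible.
\end{prop}

\begin{proof}
Fix an integer $N$ with $0.03\delta N\ge2$, and put $N_1=2N+3$. Start the chain from counting measure on $\Omega\setminus\{0\}$, which is invariant. By Lemma \ref{lem:weight}(b), the trajectories that lie in $\cM$ at all times $0,\dots,N$ have mass at most $4^n6^Ne^{-2n}$. The same holds for the times $N+3,\dots,N_1$.

Every other trajectory that avoids $\cH$ has $X_i,X_j\in\cL$ for some $i\le N$ and $N+3\le j\le N_1$. Apply Lemma \ref{lem:weight}(a) to $W_{i+1}^\top$ and to $W_j$. For given $i,j$, these trajectories have mass at most
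\[
\langle\one_\cL,W_{i+1}\cdots W_j\one_\cL\rangle\le121\,\langle\psi,W_{i+2}\cdots W_{j-1}\psi\rangle .
\]
The last product is a block because $j-i\ge3$. So this is negligible by Lemma \ref{lem:weight}(c), and there are only $(N+1)^2$ choices of $(i,j)$.
\end{proof}

\subsection{A contraction estimate}\label{sec:contr}
Let $P$ be multiplication by $\one\{|\mu|\le\delta n\}$, and let $\widehat P=FPF$. Both are orthogonal projections.

\begin{prop}[From large weight to large Fourier weight]\label{prop:contr}
Every block $W$ satisfies
\[
\|(1-\widehat P)\,W\,(1-P)\|\le e^{-cn}.
\]
\end{prop}

\begin{proof}
Let $a$ be multiplication by $|\mu|/n$ and let $b=FaF$. We replace the two projections by high powers of $a$ and $b$. The square of the resulting norm is an eigenvalue, so we are free to estimate it in a basis that is not orthogonal.

The functions $v_S$ in \eqref{eq:v} form a basis of $\cV$. Define a norm on $\cV$ by $\|\sum_Sc_Sv_S\|_\star=\sum_S|c_S|$. From the identity $|\mu|I_S(\mu)=\sum_{x\in S}(I_S-I_{S\setminus\{x\}})(\mu)$ and from \eqref{eq:v}, we get
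\[
av_S=\frac1n\sum_{x\in S}\big(v_S-\tfrac12v_{S\setminus\{x\}}\big),\qquad
bv_S=\frac1n\sum_{x\notin S}\big(v_S-\tfrac12v_{S\cup\{x\}}\big).
\]
Consequently, for every integer $J\ge1$,
\begin{equation}\label{eq:ab}
\|a^Jv_S\|_\star\le\Big(\frac{2|S|}n\Big)^J,\qquad\|b^Jv_S\|_\star\le\Big(\frac{2(n-|S|)}n\Big)^J,
\end{equation}
and $a^Jv_S$ involves only sets of size at least $|S|-J$.

In this basis \eqref{eq:onegate} reads $\Pi_ev_S=\frac25(v_{S\cup e}+v_{S\setminus e})$. Hence $W$ and $W^\top$ do not increase $\|\cdot\|_\star$. By \eqref{eq:dual}, $Wv_S=\E_S[2^{Y_t-|S|}v_{S_t}]$, where $t$ is the number of rounds in $W$. By Lemma \ref{lem:tail}, the coefficients of $Wv_S$ on the sets of size $k$ therefore add up to at most
\begin{equation}\label{eq:coef}
3\cdot2^{k-|S|}\,2^{-\min(k,\,n-|S|)}=3\cdot2^{-\min(|S|,\,n-k)}.
\end{equation}

Put $\eta=\delta^2/32$ and $J=2\lfloor\kappa n\rfloor$. Here $\kappa>0$ is an absolute constant, small enough that $J\le\eta n$ and $\eta^J\ge2^{-\eta n/2}$. We claim that
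\begin{equation}\label{eq:claim}
\|b^JWa^Jv_S\|_\star\le(8\eta)^J\qquad\text{for every }S .
\end{equation}
If $|S|\le2\eta n$, then \eqref{eq:ab} gives the bound $2^J(4\eta)^J$, as required. Otherwise $a^Jv_S$ has norm at most $2^J$ and involves only sets $S'$ with $|S'|\ge\eta n$. By \eqref{eq:coef}, the part of $Wv_{S'}$ on sets of size at most $(1-\eta)n$ has norm at most $3n2^{-\eta n}$, which is at most $\eta^J$ for large $n$. The operator $b^J$ multiplies the norm of this part by at most $2^J$, and that of the remaining part by at most $(2\eta)^J$. The total is at most $2^J\cdot2(2\eta)^J\le(8\eta)^J$. This proves \eqref{eq:claim}.

Let $K=b^{J/2}Wa^{J/2}$. The matrix $K^\top K$ has the same eigenvalues as $W^\top b^JWa^J$. The range of the latter lies in $\cV$, and hence so do its eigenvectors with non-zero eigenvalue. By \eqref{eq:claim}, $\|K\|^2\le(8\eta)^J$, that is, $\|K\|\le(\delta/2)^J$. Finally, $a\ge\delta$ on the range of $1-P$, and $b\ge\delta$ on the range of $1-\widehat P$. Inverting $a$ and $b$ on these invariant subspaces gives
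\[
\|(1-\widehat P)W(1-P)\|\le\delta^{-J}\|K\|\le2^{-J}.\qedhere
\]
\end{proof}

\subsection{Transitions between heavy strings}\label{sec:heavy}

\begin{prop}[Uniformity between heavy strings]\label{prop:heavy}
There are an absolute constant $N_2$ and a negligible $\xi$ such that every product $W$ of at least $N_2$ blocks satisfies
\[
W(\mu,\nu)\le(1+\xi)4^{-n}\qquad\text{for all }\mu,\nu\in\cH .
\]
\end{prop}

\begin{proof}
Fix $\mu\in\cH$ and blocks $W_1,W_2,\dots$. Let $f_i=\pr_\mu(X_i=\cdot\,)-4^{-n}\one$. Then $f_{i+1}=W_{i+1}^\top f_i$ and $\|f_i\|_2\le1$. We first bound the two components that Proposition \ref{prop:contr} does not control.

\medskip
\noindent{\bf Small weight.}
Let $i\ge1$. Apply Lemma \ref{lem:weight}(a) to the block $W_1\cdots W_i$. Together with \eqref{eq:count} and $0.3^{2/3}<0.45$, it gives
\begin{equation}\label{eq:P}
2^n\|Pf_i\|_2\le2^n\,\pr_\mu(X_i\in\cL)+2^{-n}(|\cL|+1)^{1/2}\le12\cdot0.9^n .
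\end{equation}

\noindent{\bf Small Fourier weight.}
Let $i\ge2$. We have $2^nFf_0=\chi_\mu-\one_0$, and $F$ commutes with every block. So
\[
2^nFf_i=W'\,W_1^\top(\chi_\mu-\one_0),\qquad\text{where }W'=W_i^\top\cdots W_2^\top .
\]
Note that $\Pi\chi_\mu(\nu)=(-1/3)^{|\supp\mu\,\cap\,\supp\nu|}$. Its absolute value is $\pr(\nu|_R=0)$, where $R\subseteq\supp\mu$ contains each site of $\supp\mu$ independently with probability $2/3$. Use $W_1^\top=W_1^\top\Pi$ and average \eqref{eq:hole} over $R$. For $\alpha\ne0$ this gives
\[
|W_1^\top\chi_\mu(\alpha)|\le3\cdot0.27^{|\alpha|}+3\big(\tfrac13+\tfrac23\cdot0.27\big)^{|\mu|}\le3\psi(\alpha)+3\cdot0.65^n .
\]
The function $W_1^\top(\chi_\mu-\one_0)$ vanishes at $0$ and agrees with $W_1^\top\chi_\mu$ elsewhere. As $W'$ is stochastic, it follows that $2^n|Ff_i|\le3W'\psi+3\cdot0.65^n$ pointwise. By \eqref{eq:count},
\begin{equation}\label{eq:Phat}
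2^n\|\widehat Pf_i\|_2=2^n\|PFf_i\|_2\le3\|W'\psi\|_2+3\,(0.65\cdot1.02)^n .
\end{equation}
This is negligible by Lemma \ref{lem:weight}(c).

\medskip
\noindent{\bf Iteration.}
For $i\ge1$, write
\[
f_{i+1}=\widehat Pf_{i+1}+(1-\widehat P)W_{i+1}^\top Pf_i+(1-\widehat P)W_{i+1}^\top(1-P)f_i .
\]
By \eqref{eq:P}, \eqref{eq:Phat} and Proposition \ref{prop:contr}, there is a negligible $\xi'$ such that
\[
2^n\|f_{i+1}\|_2\le\xi'+e^{-cn}\,2^n\|f_i\|_2 .
\]
Hence $2^n\|f_N\|_2\le N\xi'+2^ne^{-cn(N-1)}$, which is negligible for a suitable absolute constant $N$.

Take $N_2=2N$. By grouping its factors we can write $W=V_1V_2$, where each $V_i$ is a product of $N$ blocks. Both matrices are doubly stochastic, so
\[
W(\mu,\nu)-4^{-n}=\big\langle V_1(\mu,\cdot)-4^{-n}\one,\ V_2^\top(\nu,\cdot)-4^{-n}\one\big\rangle .
\]
For $\mu,\nu\in\cH$, each of the two vectors has norm $2^{-n}$ times a negligible quantity. The Cauchy--Schwarz inequality finishes the proof.
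\end{proof}

\subsection{Proof of Theorem \ref{thm:pauli}}\label{sec:glue}
Let $N=2N_1+N_2$, let $t\ge2NC_0\tau$, and take $\ell=\lfloor t/N\rfloor$. Then $\ell\ge t/(2N)\ge C_0\tau$, and $Q_t=W_1\cdots W_N$ is a product of $N$ blocks. Give the path $(x_0,\dots,x_N)$ in $\Omega\setminus\{0\}$ the mass $\prod_iW_i(x_{i-1},x_i)$. Then $Q_t(\mu,\nu)$ is the total mass of the paths from $\mu$ to $\nu$.

Call a path \emph{slow} if none of $x_0,\dots,x_{N_1}$ is heavy, or none of $x_{N-N_1},\dots,x_N$ is heavy. Let $Q^{\rm slow}(\mu,\nu)$ be the mass of the slow paths from $\mu$ to $\nu$. By Proposition \ref{prop:slow} and the invariance of counting measure, $\sum_{\mu,\nu\ne0}Q^{\rm slow}(\mu,\nu)$ is negligible.

Split every other path at its first and last heavy strings. Let $p_\mu(i,x)$ be the probability that the chain started at $\mu$ first enters $\cH$ at index $i$ and in state $x$. Let $p'_\nu(j,y)$ be the corresponding probability for the chain that starts at $\nu$ at index $N$ and runs backwards with the stochastic matrices $W_N^\top,W_{N-1}^\top,\dots$. Then
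\[
Q_t(\mu,\nu)-Q^{\rm slow}(\mu,\nu)=\sum_{\substack{i\le N_1\\ x\in\cH}}\ \sum_{\substack{j\ge N-N_1\\ y\in\cH}}p_\mu(i,x)\,(W_{i+1}\cdots W_j)(x,y)\,p'_\nu(j,y).
\]
Here $j-i\ge N_2$, and both $p_\mu$ and $p'_\nu$ have total mass at most one. By Proposition \ref{prop:heavy}, the right-hand side is at most $(1+\xi)4^{-n}$. The sum in the theorem is thus at most $\sum Q^{\rm slow}$ as soon as $\eps_t\ge\xi$. Since $\ell\ge t/(2N)$, both negligible quantities are at most $\eps_t$ for suitable $c_*,C_*$. \qed

\subsection{Proofs of Theorems \ref{thm:dec} and \ref{thm:code}}\label{sec:appl}
Let $\eps$ be the error just obtained in Theorem \ref{thm:pauli}. For non-negative functions $f,g$ on $\Omega$, that theorem gives
\begin{equation}\label{eq:bilinear}
\sum_{\mu,\nu\ne0}f(\mu)Q_t(\mu,\nu)g(\nu)\le(1+\eps)4^{-n}\sum_\mu f(\mu)\sum_\nu g(\nu)+\eps\max f\,\max g .
\end{equation}
We prove the two theorems with errors $C\eps^{1/4}$ and $2\eps$. A final adjustment of $c_*,C_*$ then puts all three errors in the form \eqref{eq:tau}.

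\medskip
\noindent{\bf Decoupling.}
Since $\Dec\le2$, we may assume that $\eps\le1/16$ and $\Gamma=\Gamma(\rho,\cT)\le2$. Put $\rho_\mu=\tr_A[\sigma_\mu\rho]$ and $\omega_\nu=2^{-n}\cT(\sigma_\nu)$. Then
\[
\rho=2^{-n}\sum_\mu\sigma_\mu\otimes\rho_\mu,\qquad\omega=2^{-n}\sum_\nu\sigma_\nu^\top\otimes\omega_\nu .
\]
As $1\pm\sigma_\mu\ge0$, we have $-\rho_E\le\rho_\mu\le\rho_E$ and $-\omega_B\le\omega_\nu\le\omega_B$. Also $\Dec(U_t)=\|\Xi\|_1$, where
\[
\Xi=\sum_{\mu,\nu\ne0}u_{\mu\nu}\,\omega_\nu\otimes\rho_\mu .
\]

For an invertible state $\zeta$ and a Hermitian $X$, write $q_\zeta(X)=\tr[\zeta^{-1/2}X\zeta^{-1/2}X]$, tensoring $\zeta$ with an identity where needed. Fix invertible states $\zeta_0$ on $E$ and $\theta_0$ on $B$. Put $s=\eps^{1/4}\le1/2$ and
\[
\zeta=(1-s)\zeta_0+s\rho_E,\qquad\theta=(1-s)\theta_0+s\omega_B .
\]
H\"older's inequality for Schatten norms, with exponents $4,2,4$, gives $\|\Xi\|_1^2\le q_{\theta\otimes\zeta}(\Xi)$. By \eqref{eq:second},
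\begin{equation}\label{eq:holder}
\E\|\Xi\|_1^2\le\sum_{\mu,\nu\ne0}q_\zeta(\rho_\mu)\,Q_t(\mu,\nu)\,q_\theta(\omega_\nu).
\end{equation}
We have $\zeta\ge(1-s)\zeta_0$, and $x\mapsto x^{-1/2}$ is operator decreasing. Hence
\[
\sum_\mu q_\zeta(\rho_\mu)=2^nq_\zeta(\rho)\le\frac{2^n}{1-s}\,q_{\zeta_0}(\rho).
\]
Next, $q_\zeta(\rho_E)-q_\zeta(\rho_\mu)=\tr[\zeta^{-1/2}(\rho_E-\rho_\mu)\zeta^{-1/2}(\rho_E+\rho_\mu)]\ge0$. Since $\zeta^{-1/2}\rho_E\zeta^{-1/2}\le1/s$, it follows that
\[
\max_\mu q_\zeta(\rho_\mu)\le q_\zeta(\rho_E)\le1/s .
\]
The same two bounds hold for $\omega$ and $\theta$. Apply \eqref{eq:bilinear} to \eqref{eq:holder}, and take the infimum over $\zeta_0$ and $\theta_0$. This gives
\[
\E\|\Xi\|_1^2\le\frac{1+\eps}{(1-s)^2}\,\Gamma^2+\frac\eps{s^2}.
\]
Taking square roots and using $\Gamma\le2$, we obtain $\E\Dec(U_t)\le\Gamma+C\eps^{1/4}$. \qed

\medskip
\noindent{\bf Code distance.}
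For a Clifford circuit, $Q_t(\mu,\nu)$ is the probability that $U_t\sigma_\mu U_t^*=\pm\sigma_\nu$. Let $f$ be the indicator of the $2^{n+k}$ strings that equal $I$ or $Z$ on every non-logical input. Up to phase, their images under $U_t$ are exactly the Pauli operators that commute with the stabilizer of the code. If the distance is at most $d$, then one of these images has weight between $1$ and $d$. Let $g$ be the indicator of the strings of such weights, and put $V=2^{k-n}\sum_{j=1}^d\binom nj3^j$. By the union bound and \eqref{eq:bilinear}, the probability in question is at most $\min(1,(1+\eps)V+\eps)\le V+2\eps$. \qed

\subsection{The standard architectures and lower bounds}\label{sec:ex}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
In each case we exhibit a profile. The claims then follow from \eqref{eq:tau}.

(a) and (b). Suppose that a round lists every edge of a graph of maximum degree $\Delta$. The edges of $\partial S$ form a bipartite graph, so they split into $\Delta$ matchings. Thus $M(S)\ge|\partial S|/\Delta$. In (b) we may take $\phi(k)=hk/\Delta$, which gives $\tau\le\Delta h^{-1}(1+\log n)$. In the box $[L]^D$, every set with $1\le|S|\le n/2$ has $|\partial S|\ge|S|^{1-1/D}$ \cite{BL}. So in (a) we may take $\phi(k)=k^{1-1/D}/(2D)$, which gives $\tau\le2D^2n^{1/D}$.

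(c) Let a round be one matching, and let $|S|=k\le n/2$. Reveal the partners of unmatched sites of $S$ one at a time. This can be done at least $\lceil k/2\rceil$ times. At each of the first $\lceil k/2\rceil$ times, at least $n/4$ sites outside $S$ are unmatched, so the new pair crosses $S$ with conditional probability at least $1/4$. Hence $\E\,2^{-M(S)}\le(7/8)^{k/2}$, and $\phi(k)=ck$ is a profile.

(d) Let a round consist of $n$ gates, and collect disjoint crossing pairs greedily. While fewer than $k/2$ have been collected, the next pair is collected with conditional probability at least $(k/2)(n/4)/\binom n2\ge k/(4n)$. Comparison with a binomial variable gives
\[
\E\,2^{-M(S)}\le\min\big(2^{-k/2}+e^{-k/8},\ \tfrac12(1+e^{-1/4})\big)\le2^{-ck}.
\]
So $\phi(k)=ck$ is again a profile. The depth of a circuit with $m$ gates is the length of its longest subsequence in which consecutive gates share a qubit. The expected number of such subsequences of length $r$ is at most $\binom mr(4/n)^{r-1}\le n(4em/(nr))^r$. For $m=O(n\log n)$, this tends to zero when $r$ is a large enough multiple of $\log n$.
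\end{proof}

\noindent{\bf Lower bounds.}
These hold for every choice of the gates. Fix $S$ with $1\le|S|\le n/2$ and let $E$ be trivial. Let $\rho$ be $|0\cdots0\rangle$ on $S$ and maximally mixed elsewhere, and let $\cT$ trace out $S^c$. Then $H_2(A|E)_\rho=n-|S|$ and $H_2(A|B)_\omega\ge n-2|S|$, so $\Gamma\le2^{-n/4}$. Since $\omega_B$ is maximally mixed, $\Dec(U)\ge1$ whenever the output state has rank at most $2^{|S|-1}$. This happens in two situations.
\begin{enumerate}[(i)]
\item The number $m$ of gates crossing $S$ is less than $|S|/2$. Then $U$ is a sum of at most $4^m$ operators that are products across the cut, and the output has rank at most $4^m$.
\item The set $S$ contains a qubit $x$ together with its forward light cone. Then $UZ_xU^*$ acts only on $S$, is traceless, has eigenvalues $\pm1$, and has expectation $1$ in the output state.
\end{enumerate}
Situation (i), for a set attaining the edge expansion, shows that (b) needs at least $1/(2h)$ rounds. At depth $r$, a light cone has at most $2^r$ qubits, and at most $(2r+1)^D$ qubits in the box. So (ii) shows that (a) needs depth $\Omega(n^{1/D})$ and that (b) needs depth $\Omega(\log n)$. In (d), take any $S$ with $|S|=\lfloor n/2\rfloor$. After at most $\frac14n\log n$ gates, the expected number of qubits of $S$ that have met no two-qubit gate is at least $c\sqrt n$. These events are pairwise negatively correlated. Hence such a qubit exists with high probability, and (ii) applies.

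Finally, if $x$ is a logical input, then $UZ_xU^*$ is a non-trivial logical operator supported on the light cone of $x$. The distance of the code is therefore at most the size of that cone, which gives the stated lower bounds for linear distance.

\end{document}
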